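\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\e}{\mathbf{e}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{\bf Percolation of minority spins in four and more dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Below the critical temperature of the Ising model on $\ZZ^d$, most spins in the minus phase are negative. Can the positive ones still form an infinite cluster? Aizenman-Bricmont-Lebowitz showed in 1987 that they can if $d$ is large, and Jiang-Lang recently reached $d\geq 8$. The answer is expected to be yes for all $d\geq 3$. We prove this for all $d\geq 4$. We also show that in these dimensions, the graph formed by the plus spins of a critical configuration has bond percolation threshold exactly $1-e^{-2\beta_c}$, and that the finite clusters of the slightly supercritical FK-Ising model percolate. The proof uses no numerical estimates. It shows that the boundary of a large finite cluster would magnetize its surroundings more strongly than Gaussian domination allows. In $d=4$, this last step rests on the marginal triviality of the critical model.
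\end{abstract}

\section{Introduction}

In the Ising model, every vertex $x$ of $\ZZ^d$ carries a spin $\sigma_x\in\{-1,+1\}$. For a finite set $\Lambda\subset\ZZ^d$, an inverse temperature $\beta>0$ and a field $H:\Lambda\to\RR$, we write $\langle\cdot\rangle_{\Lambda,\beta,H}$ for expectation under the probability measure on $\{-1,+1\}^\Lambda$ with weights
\[
\exp\Big(\beta\sum_{\{x,y\}}\sigma_x\sigma_y+\sum_{x\in\Lambda}H(x)\sigma_x\Big),
\]
where the first sum is over nearest-neighbor edges inside $\Lambda$. For a constant field $h\neq0$ there is a unique Gibbs measure $\mu_{\beta,h}$ on $\ZZ^d$. Its limit $\mu^-_\beta$ as $h\uparrow0$ is called the minus phase. The critical point
\[
\beta_c=\beta_c(d)=\inf\{\beta:\mu_\beta^-[\sigma_0]<0\}
\]
lies in $(0,\infty)$ for all $d\geq2$ (see for example \cite[Chapter~3]{FV}).

A plus cluster is a connected component of the subgraph of $\ZZ^d$ induced by $\{x:\sigma_x=+1\}$, and minus clusters are defined in the same way. When $\beta>\beta_c$, the plus spins are in the minority under $\mu^-_\beta$, and when $\beta$ is large the Peierls argument shows that all their clusters are finite. Set
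\[
\beta_+(d)=\sup\{\beta\geq\beta_c:\mu^-_\beta(\text{there is an infinite plus cluster})>0\},
\]
with $\beta_+=\beta_c$ if there is no such $\beta$. In two dimensions, $\beta_+=\beta_c$ \cite{CNPR}. In three dimensions, simulations going back to M\"uller-Krumbhaar \cite{MK} indicate that the minority spins keep percolating for some time after the magnetization appears, and it is believed that
\begin{equation}\label{eq: conjecture}
\beta_+(d)>\beta_c(d)
\end{equation}
for every $d\geq3$. Aizenman-Bricmont-Lebowitz \cite{ABL} proved \eqref{eq: conjecture} for large $d$.

This is a strong form of the problem of percolation of finite clusters. Grimmett-Holroyd-Kozma \cite{GHK} asked whether, in independent bond percolation, the complement of the infinite cluster has an infinite component for some $p>p_c$. They showed that it does for $d\geq19$, and Bock-Damron-Newman-Sidoravicius \cite{BDNS} obtained $d\geq10$ using shielded paths. The minus phase is produced from the FK-Ising model by giving spin $-1$ to the infinite cluster and independent fair signs to the finite ones. So \eqref{eq: conjecture} says that a random half of the finite FK clusters already percolates. (The link between the two problems is also discussed in \cite{MP}.) Jiang-Lang \cite{JL} recently treated both, obtaining $d\geq9$ for independent percolation and
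\begin{equation}\label{eq: JL}
\beta_+(d)>\beta_c(d)\text{ for }d\geq8.
\end{equation}
Their proof shows that the plus spins dominate an independent site percolation, whose density is then compared with a bound for the site threshold. They report that even with simulated critical values this reaches only $d\geq5$, and they expect the domination to be false for $d=3,4$.

We will prove \eqref{eq: conjecture} for all $d\geq4$ by an argument that takes place at large scales and makes no comparison with independent percolation. It starts from an idea that Bricmont-Lebowitz-Maes \cite{BLM} used for the Gaussian free field: explore a cluster, and consider the conditional mean of the field that remains. (The analogue of \eqref{eq: conjecture} for the free field was later proved by Drewitz-Pr\'evost-Rodriguez \cite{DPR}, using random interlacements.) For the free field the conditional mean is harmonic, so the boundary values are felt undiminished throughout the region they enclose. For the critical Ising model their influence decays with distance, and the argument of \cite{BLM} does not apply.

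We replace harmonicity by two estimates that feed into each other. First, if the explored set is likely to be hit by a random walk in a box of size $s$, then its boundary induces a magnetization at least of order $1/s$ in the neighboring boxes. Second, by Gaussian domination, a magnetization of this size can rarely fill a box unless the explored set is likely to be hit in that box too. The cluster therefore spreads from box to box. The fluctuations permitted by Gaussian domination at scale $s$ have order $s^{1-d/2}$, so $d=4$ is borderline. There we gain a divergent factor from the improved tree diagram bound of Aizenman and Duminil-Copin \cite{ADC}.

\subsection{Main results}

Our main theorem allows a negative field and a random deletion of edges. Given $r\in[0,1]$, retain each edge of $\ZZ^d$ with probability $r$, independently of the other edges and of the spins. Call an edge \emph{open} if it is retained and both of its endpoints have spin $+1$.

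\begin{theorem}\label{thm: main}
Let $d\geq4$ and $1-e^{-2\beta_c}<r\leq1$. There is $\epsilon=\epsilon(d,r)>0$ such that if
\[
|\beta-\beta_c|\leq\epsilon\quad\text{and}\quad h\geq-\epsilon,
\]
then under every Gibbs measure with parameters $(\beta,h)$ there is a.s.\ an infinite self-avoiding path of open edges.
\end{theorem}

The critical behavior enters through a lower bound on the influence of a set of plus spins. For finite $A\subset\ZZ^d$, define
\[
M_\beta(A,x)=\lim_{\Lambda\uparrow\ZZ^d}\langle\sigma_x\mid\sigma\equiv+1\text{ on }A\rangle_{\Lambda,\beta,0}.
\]
Write $B_n=[-n,n]^d\cap\ZZ^d$. For an integer $s\geq1$, we call a set $A\subset B_{2s}$ \emph{$s$-thick} if simple random walk, started from any point of $B_s$, visits $A$ with probability at least $1/2$. Put
\[
M_\beta(s)=\min\{M_\beta(A,x):A\text{ is $s$-thick and }x\in B_{3s}\}.
\]

\begin{theorem}\label{thm: influence}
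If $d\geq5$, then $\inf_{s\geq1}sM_{\beta_c}(s)>0$. If $d=4$, then
\[
\limsup_{s\to\infty}sM_{\beta_c}(s)=\infty.
\]
\end{theorem}

For plus spins on the whole boundary of a box, van Engelenburg-Garban-Panis-Severo \cite{EGPS} showed that the magnetization at the center has order $1/s$ for $d\geq5$ and is $s^{-1+o(1)}$ for $d=4$. We need sets of arbitrary shape, and in $d=4$ we need to beat $1/s$.

Taking $r=1$ in Theorem~\ref{thm: main} extends \eqref{eq: JL} down to the upper critical dimension.

\begin{corollary}\label{cor: minority}
For $d\geq4$,
\[
\beta_+(d)>\beta_c(d).
\]
Moreover, for all $(\beta,h)$ in a neighborhood of $(\beta_c,0)$, under every Gibbs measure there are a.s.\ both an infinite plus cluster and an infinite minus cluster.
\end{corollary}

The range of $r$ in Theorem~\ref{thm: main} cannot be enlarged. Its endpoint is the bond probability that Coniglio-Klein \cite{CK} used to define critical droplets.

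\begin{corollary}\label{cor: threshold}
For $d\geq4$ and $\mu^-_{\beta_c}$-almost every $\sigma$, the critical probability for independent bond percolation on the graph induced by $\{x:\sigma_x=+1\}$ equals $1-e^{-2\beta_c}$.
\end{corollary}

We also answer the question of \cite{GHK} for the FK-Ising model, that is, the wired random-cluster model with cluster weight $2$. Its critical point is $p_c^{FK}=1-e^{-2\beta_c}$.

\begin{corollary}\label{cor: FK}
For $d\geq4$ and all $p>p_c^{FK}$ close enough to $p_c^{FK}$, the graph obtained by removing the vertices of the infinite FK-Ising cluster from $\ZZ^d$ a.s.\ has an infinite component.
\end{corollary}

\begin{remark}
Only the case $d=3$ of \eqref{eq: conjecture} is left open. There our argument would need $s^{1/2}M_{\beta_c}(s)$ to be large for some $s$, whereas this quantity is expected to tend slowly to zero. Note also that our results concern a neighborhood of $\beta_c$. For $d\geq8$, coexistence of infinite clusters for all smaller $\beta$ is proved in \cite{JL}.
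\end{remark}

\subsection{Outline of the paper}

Section~\ref{sec: short} recalls why \eqref{eq: conjecture} is easy when $d$ is large. In Section~\ref{sec: theorems}, we list the results that we take from the literature and prove Theorems~\ref{thm: main} and \ref{thm: influence}. The three corollaries are deduced in Section~\ref{sec: corollaries}.

\section{Short proof of $\beta_+(d)>\beta_c(d)$ for large $d$}\label{sec: short}

The following argument is essentially that of \cite{ABL}, and it is not used later. Whatever the other spins are, the conditional probability under $\mu^-_\beta$ that $\sigma_x=+1$ is at least $(1+e^{4d\beta})^{-1}$. The plus spins therefore dominate independent site percolation with this density. The infrared bound \cite{FSS} gives $\beta_c(d)\leq C_0/d$ for an absolute constant $C_0$ and all $d\geq3$. At $\beta=2C_0/d$, the density is $(1+e^{8C_0})^{-1}$, which does not depend on $d$. Since the site threshold of $\ZZ^d$ tends to zero, $\beta_+(d)\geq2C_0/d>\beta_c(d)$ for large $d$.

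This proof, like its refinement in \cite{JL}, treats each spin as if it were surrounded by minus spins. It does not use the fact that the two signs are almost equally frequent near $\beta_c$. The proof in the next section depends on that fact.

\section{Proofs of Theorems~\ref{thm: main} and \ref{thm: influence}}\label{sec: theorems}

From now on $d\geq4$. The letters $c,C$ denote positive constants that depend only on $d$ and may change from line to line. We write $|x|$ for the supremum norm, $[x]=\max\{|x|,1\}$, and $(f,g)=\sum_xf(x)g(x)$.

Let $(X_t)$ be the continuous-time simple random walk with generator $\Delta f(x)=\sum_{y\sim x}(f(y)-f(x))$. We write $P_x$ and $E_x$ when it starts from $x$. Its Green function $\Gamma$ solves $-\Delta\Gamma=\mathbf 1_{\{0\}}$ and satisfies \cite[Chapter~4]{LL}
\begin{equation}\label{eq: green}
c[x]^{2-d}\leq\Gamma(x)\leq C[x]^{2-d},\qquad|\Gamma(x)-\Gamma(y)|\leq C[x]^{1-d}\text{ for }y\sim x.
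\end{equation}
The energy of a finitely supported function $f$ is $\cE(f)=(f,\Gamma*f)$. We will use the elementary bound
\begin{equation}\label{eq: convolution}
\sum_w[x-w]^{-a}[w-y]^{-b}\leq C_{a,b}[x-y]^{d-a-b}\quad\text{for }a,b<d<a+b.
\end{equation}

The following facts about the Ising model are known.
\begin{enumerate}
\item[(A)] \emph{Classical inequalities} (\cite[Chapter~3]{FV} and \cite{GHS}). For $H\geq0$, the magnetization $\langle\sigma_x\rangle_{\Lambda,\beta,H}$ is nonnegative and nondecreasing in $\Lambda$, $\beta$ and $H$ (Griffiths), and $t\mapsto\langle\sigma_x\rangle_{\Lambda,\beta,tH}$ is concave on $[0,\infty)$ (GHS). The partition function is nonzero for complex fields whose real parts are all positive (Lee-Yang).

\item[(B)] \emph{Nonzero field} \cite[Chapters~3 and 6]{FV}. For $h\neq0$, the measure $\mu_{\beta,h}$ is mixing and is the limit of the finite-volume measures with free or periodic boundary conditions. It is stochastically dominated by every Gibbs measure with parameters $(\beta,h')$ with $h'\geq h$.

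\item[(C)] \emph{Continuity} \cite{AF,ADS}. One has $\mu^-_{\beta_c}[\sigma_0]=0$. The magnetization with plus boundary conditions is a decreasing limit of continuous functions of $(\beta,h)$, so it follows that $\mu_{\beta,h}[\sigma_0]\to0$ as $(\beta,h)\to(\beta_c,0)$.

\item[(D)] \emph{Gaussian domination} \cite{FSS}. On a torus of even side, with any constant field, every real function $\phi$ satisfies
\[
\big\langle e^{\beta(\sigma,-\Delta\phi)}\big\rangle\leq e^{\frac\beta2(\phi,-\Delta\phi)}.
\]

\item[(E)] \emph{The critical two-point function.} Let $\langle\cdot\rangle_c=\lim_{\Lambda\uparrow\ZZ^d}\langle\cdot\rangle_{\Lambda,\beta_c,0}$, and put $G(x)=\langle\sigma_0\sigma_x\rangle_c$ and $g(n)=G(n\e_1)$. By \cite{MMS}, $g$ is nonincreasing and $g(\|x\|_1)\leq G(x)\leq g(|x|)$. The infrared bound gives $G(x)\leq C[x]^{2-d}$ (see \cite[Section~5]{ADC}). Duminil-Copin and Panis \cite{DP} proved that, for $n\geq2$,
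\begin{equation}\label{eq: DP}
g(n)\geq cn^{2-d}\text{ if }d\geq5,\qquad g(n)\geq\frac{c}{n^2\log n}\text{ if }d=4.
\end{equation}

\item[(F)] \emph{Tree diagram bounds.} Let $U_4(x_1,\dots,x_4)$ be the joint cumulant of $\sigma_{x_1},\dots,\sigma_{x_4}$ under $\langle\cdot\rangle_c$. Aizenman \cite{A} proved that
\begin{equation}\label{eq: tree}
|U_4(x_1,\dots,x_4)|\leq2\sum_w\prod_{i=1}^4G(x_i-w).
\end{equation}
For $d=4$, Aizenman and Duminil-Copin \cite[Theorem~1.3]{ADC} proved that if the four points are at distance more than $L$ from one another, then the factor $2$ may be replaced by $Cb(L)^{-c}$, where $b(L)=\sum_{x\in B_L}G(x)^2$.
\end{enumerate}

By Griffiths' inequality, the limit defining $M_\beta(A,x)$ is increasing and $M_\beta(A,x)$ is nondecreasing in $A$. For fixed $s$, the function $\beta\mapsto M_\beta(s)$ is a finite minimum of suprema of continuous functions, so it is lower semicontinuous.

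We first put (D) in the form that we need.

\begin{lemma}\label{lem: GD}
Let $h\neq0$, $\mu=\mu_{\beta,h}$ and $\bar\sigma_x=\sigma_x-\mu[\sigma_0]$. For every finitely supported $f$,
\[
\mu\big[e^{(f,\bar\sigma)}\big]\leq e^{\cE(f)/(2\beta)}.
\]
\end{lemma}

\begin{proof}
By (B), the inequality in (D) holds for $\mu$ whenever $\phi$ has finite support. Let $B_n$ contain the support of $f$, let $\Gamma_n$ be the Green operator of the walk killed on leaving $B_n$, and take $\phi=\beta^{-1}\Gamma_nf$. Then $-\beta\Delta\phi=f-f_n$, where
\[
f_n(y)=\sum_xf(x)P_x(\text{the first point visited outside }B_n\text{ is }y).
\]
Hence $\mu[e^{(f-f_n,\sigma)}]\leq e^{(f,\Gamma_nf)/(2\beta)}$, and $(f,\Gamma_nf)\to\cE(f)$. We have $\sum f_n=\sum f$ and $\|f_n\|_1\leq\|f\|_1$, and transience gives $\|f_n\|_\infty\to0$. Since the covariance of two distant spins tends to zero, $(f_n,\sigma)\to\mu[\sigma_0]\sum f$ in $L^2(\mu)$. Fatou's lemma finishes the proof.
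\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: main}, assuming Theorem~\ref{thm: influence}]
By monotonicity in $r$ and by (B), we may assume that $r<1$ and $h=-\epsilon$.

We begin by choosing the parameters. Since $r>1-e^{-2\beta_c}$, there are $\gamma,\epsilon_0\in(0,\beta_c/2)$ such that
\begin{equation}\label{eq: gamma}
\beta+\tfrac12\log(1-r)\leq-\gamma\quad\text{whenever }|\beta-\beta_c|\leq\epsilon_0.
\end{equation}
Put $\kappa=\gamma/(2\beta_c)$, so that $\kappa\leq\gamma/\beta\leq1$ for these $\beta$. Define
\[
a(s)=s^{-1}\text{ if }d=4,\qquad a(s)=s^{-5/4}\text{ if }d\geq5.
\]
Let $\lambda=\lambda(d)$ be the constant from Lemma~\ref{lem: circuits} below, and set $K=8d\lambda$. By Theorem~\ref{thm: influence}, we can fix $s$ with $\kappa M_{\beta_c}(s)>2Ka(s)$. By lower semicontinuity and (C), we can then fix $\epsilon\in(0,\epsilon_0)$ such that, whenever $|\beta-\beta_c|\leq\epsilon$,
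\begin{equation}\label{eq: choice}
\kappa M_\beta(s)\geq2Ka(s)\quad\text{and}\quad m:=-\mu_{\beta,-\epsilon}[\sigma_0]\leq Ka(s).
\end{equation}

Take such a $\beta$, and let $\PP$ be the joint law of the spins, distributed as $\mu_{\beta,-\epsilon}$, and the retained edges. This law is ergodic, so the existence of an infinite open path has probability $0$ or $1$. Suppose for a contradiction that the probability is $0$. Let $\cC$ consist of $B_{3s}$ and all vertices joined to $B_{3s}$ by open paths. Then $\cC$ is a.s.\ finite. Define
\[
u(x)=-\EE\big[\sigma_x\mid\cC,(\sigma_y)_{y\in\cC}\big]\quad\text{and}\quad v(x)=u(x)-m.
\]
Conditional Jensen, Lemma~\ref{lem: GD} and the inequality $\beta\geq\beta_c/2$ give
\begin{equation}\label{eq: subgaussian}
\EE e^{(f,v)}\leq e^{\cE(f)/\beta_c}\quad\text{for every deterministic, finitely supported }f.
\end{equation}

We claim that a.s.,
\begin{equation}\label{eq: u_lower}
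u(x)\geq\kappa M_\beta(\cC,x)\quad\text{for all }x\notin\cC.
\end{equation}
To see this, fix a finite set $A$ and $\eta\in\{-1,+1\}^A$ such that the event $\{\cC=A,\ \sigma|_A=\eta\}$ has positive probability. It is a cylinder event, so by (B) we may compute in a large finite $\Lambda$ and then let $\Lambda\uparrow\ZZ^d$. The event requires that $\sigma|_A=\eta$, that a certain condition hold for the retained edges inside $A$, and that no edge from $A$ to its complement be open. Given the spins, the last requirement has probability
\[
\prod(1-r)^{(1+\sigma_y)/2},
\]
where the product is over edges $\{y',y\}$ with $y'\in A$, $\eta_{y'}=+1$ and $y\notin A$. So, conditionally on the event, the spins in $\Lambda\setminus A$ form an Ising model. Its field at $y$ is $-\epsilon$ plus one term for each neighbor $y'\in A$. That term is $-\beta$ if $\eta_{y'}=-1$, and it is $\beta+\frac12\log(1-r)$ if $\eta_{y'}=+1$. Both values are at most $-\gamma$. If $n_A(y)$ is the number of neighbors of $y$ in $A$, then spin-flip symmetry and the Griffiths and GHS inequalities show that the conditional mean of $-\sigma_x$ is at least
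\[
\langle\sigma_x\rangle_{\Lambda\setminus A,\beta,\gamma n_A}\geq\frac\gamma\beta\langle\sigma_x\rangle_{\Lambda\setminus A,\beta,\beta n_A}=\frac\gamma\beta\langle\sigma_x\mid\sigma\equiv+1\text{ on }A\rangle_{\Lambda,\beta,0}.
\]
This proves \eqref{eq: u_lower}.

We now pass to a coarse lattice. Identify $\ZZ^2$ with $\ZZ^2\times\{0\}^{d-2}$, and call its elements sites. For a site $z$, put $Q_z=sz+B_{2s}$ and
\[
\Phi_z(x)=\sum_{y\in Q_z}\Gamma(x-y)v(y),
\]
so that $-\Delta\Phi_z=v$ on $Q_z$. Call $z$ \emph{bad} if
\begin{equation}\label{eq: bad}
\max_{x\in sz+B_{3s}}|\Phi_z(x)|>\lambda s^2a(s).
\end{equation}
Call $z$ \emph{occupied} if $(\cC\cap Q_z)-sz$ is $s$-thick. The central step of the proof is that
\begin{equation}\label{eq: spreading}
\text{a nearest neighbor of an occupied site is occupied or bad.}
\end{equation}

Let $z'$ be occupied, and let $z$ be a nearest neighbor of $z'$ that is not bad. Since $Q_z\subset sz'+B_{3s}$, the bounds \eqref{eq: u_lower} and \eqref{eq: choice} give
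\[
v(x)\geq\kappa M_\beta(\cC\cap Q_{z'},x)-m\geq Ka(s)\quad\text{for all }x\in Q_z\setminus\cC.
\]
Keeping $\cC$ and $v$ fixed, start the walk at any $x\in sz+B_s$. Let $T$ be the first time at which it is in $\cC$ or outside $Q_z$. Then $X_T\in sz+B_{3s}$, and Dynkin's formula gives
\[
Ka(s)E_xT\leq E_x\int_0^Tv(X_t)\,dt=\Phi_z(x)-E_x\Phi_z(X_T)\leq2\lambda s^2a(s).
\]
Thus $E_xT\leq s^2/(4d)$. On the other hand, $\|X_t-x\|_2^2-2dt$ is a martingale, so
\[
s^2P_x(X_T\notin Q_z)\leq E_x\|X_T-x\|_2^2=2dE_xT\leq s^2/2.
\]
The walk therefore visits $\cC\cap Q_z$ with probability at least $1/2$. This means that $z$ is occupied, and it proves \eqref{eq: spreading}.

Every site $z$ with $|z|\leq1$ is occupied, because $Q_z\subset B_{3s}\subset\cC$. Only finitely many sites are occupied, because $\cC$ is finite. Consider the nearest-neighbor component of the origin in the set of occupied sites. Its exterior vertex boundary contains a $*$-circuit around $[-1,1]^2$, that is, a circuit whose steps have supremum norm one. By \eqref{eq: spreading}, every site of this circuit is bad. So a $*$-circuit of bad sites around $[-1,1]^2$ exists with probability one. In view of \eqref{eq: subgaussian}, this contradicts the following lemma.
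\end{proof}

\begin{lemma}\label{lem: circuits}
There is $\lambda=\lambda(d)$ with the following property. Let $s\geq1$, let $v:\ZZ^d\to\RR$ be any random function satisfying \eqref{eq: subgaussian}, and define bad sites by \eqref{eq: bad}. Then the probability that there is a $*$-circuit of bad sites around $[-1,1]^2$ is at most $1/2$.
\end{lemma}

\begin{proof}
For $f$ supported in $Q_0$, put $N(f)=\cE(|f|)^{1/2}$. A \emph{test} is a pair $(\varphi,t)$, where $t>0$ and $\varphi$ is supported in $Q_0$ with $N(\varphi)\leq1$. We say that a site $z$ \emph{fails} this test if $(\varphi(\cdot-sz),v)\geq t$.

We first construct a finite deterministic list $\mathcal T$ of tests such that each bad site fails one of them, and such that for every fixed $c_1>0$,
\begin{equation}\label{eq: tests}
\sum_{(\varphi,t)\in\mathcal T}e^{-c_1t^2}\to0\quad\text{as }\lambda\to\infty,\text{ uniformly in }s.
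\end{equation}
By translation it is enough to consider the site $0$. For $x\in B_{3s}$, let $f_x(y)=\Gamma(x-y)\mathbf 1_{Q_0}(y)$, so that $\Phi_0(x)=(f_x,v)$.

If $d\geq5$, then \eqref{eq: green} and \eqref{eq: convolution} give
\[
N(f_x)^2\leq C\sum_{y\in Q_0}[x-y]^{2-d}[x-y]^{4-d}\leq Cs.
\]
The threshold in \eqref{eq: bad} is $\lambda s^{3/4}$. After normalizing the functions $\pm f_x$, we obtain at most $Cs^d$ tests, each with $t=c\lambda s^{1/4}$. These satisfy \eqref{eq: tests}.

If $d=4$, we use chaining. By \eqref{eq: green}, $\|\Gamma\mathbf 1_{B_n}\|_{3/2}\leq Cn^{2/3}$. Young's inequality then shows that for $f$ supported in $Q_0$,
\[
N(f)^2\leq\|\Gamma\mathbf 1_{B_{4s}}\|_{3/2}\|f\|_{3/2}^2\leq Cs^{2/3}\|f\|_{3/2}^2.
\]
If $|x-x'|=\ell\geq1$, then $\|f_x-f_{x'}\|_{3/2}\leq C\ell^{2/3}$. Indeed, for $|y-x|\leq2\ell$ we bound the two functions separately, and for $|y-x|>2\ell$ their difference is at most $C\ell|y-x|^{-3}$. Consequently
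\begin{equation}\label{eq: increments}
N(f_0)\leq Cs\quad\text{and}\quad N(f_x-f_{x'})\leq Cs^{1/3}|x-x'|^{2/3}.
\end{equation}
Choose subsets $D_0=\{0\},D_1,\dots,D_J=B_{3s}$ of $B_{3s}$ such that $\#D_j\leq C2^{4j}$ and every point of $B_{3s}$ is within distance $3s2^{-j}$ of $D_j$. The function of level $0$ is $f_0$. For $j\geq1$, the functions of level $j$ are the differences $f_x-f_{x'}$, where $x\in D_j$ and $x'$ is a fixed closest point to $x$ in $D_{j-1}$. By \eqref{eq: increments}, a function $f$ of level $j$ has $N(f)\leq Cs2^{-2j/3}$.

Every $f_x$ is a sum of one function from each level, and $\sum_{j\geq0}2^{-j/3}<5$. So if $0$ is bad, then for some $j$, some function $f$ of level $j$ has $|(f,v)|\geq\lambda s2^{-j/3}/5$. After normalizing and including both signs, we obtain at most $C2^{4j}$ tests with $t=c\lambda2^{j/3}$ for each $j$. These again satisfy \eqref{eq: tests}.

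Next we bound the probability that many sites are bad. Call a set $\{z_1,\dots,z_k\}$ of sites \emph{sparse} if
\[
|z_i-z_j|\geq5\text{ for }i\neq j,\quad\text{and}\quad\sum_{j\neq i}|z_i-z_j|^{-2}\leq1\text{ for all }i.
\]
Given such a set and tests $(\varphi_i,t_i)$, put $f=\sum_it_i\varphi_i(\cdot-sz_i)$. Since $\Gamma\geq cs^{2-d}$ on $B_{4s}$, we have $\|\varphi_i\|_1^2\leq Cs^{d-2}$. The boxes $Q_{z_i}$ and $Q_{z_j}$ are at distance at least $s|z_i-z_j|/5$. Therefore
\[
\cE(f)\leq\sum_it_i^2+C\sum_{i\neq j}t_it_j|z_i-z_j|^{2-d}\leq C\sum_it_i^2.
\]
If each $z_i$ fails its test, then $(f,v)\geq\sum_it_i^2$. By Markov's inequality and \eqref{eq: subgaussian}, applied to a small multiple of $f$, this has probability at most $\exp(-c_1\sum_it_i^2)$ for some $c_1=c_1(d)>0$. Summing over the choices of tests, we get
\begin{equation}\label{eq: many_bad}
\PP(z_1,\dots,z_k\text{ are all bad})\leq\delta^k,\quad\text{where }\delta=\sum_{(\varphi,t)\in\mathcal T}e^{-c_1t^2}.
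\end{equation}

Last, we extract sparse sets from a circuit, using the binary tree construction of R\'ath \cite{R}. Let $\ell_n=20^n$. For $z\in\ell_n\ZZ^2$, say that a $*$-circuit \emph{crosses} $(n,z)$ if it has a point within distance $\ell_n/2$ of $z$ and a point at distance at least $\ell_n$ from $z$. A circuit that crosses $(0,z)$ contains $z$. A circuit that crosses $(n,z)$ with $n\geq1$ has points $x_1$ and $x_2$ at distances exactly $\ell_n/2$ and $\ell_n$ from $z$. Let $z_1$ and $z_2$ be closest points to them in $\ell_{n-1}\ZZ^2$. Then the circuit crosses both $(n-1,z_1)$ and $(n-1,z_2)$, and
\[
|z_1-z|,|z_2-z|\leq\ell_n,\qquad|z_1-z_2|\geq9\ell_{n-1}.
\]
Given $z$, there are at most $41^4$ possibilities for the pair $(z_1,z_2)$.

Iterating from $(n,z)$ down to level $0$ produces one of at most $41^{4\cdot2^n}$ binary trees, and the $2^n$ leaves of this tree lie on the circuit. The leaves below a node of level $k$ are within distance $2\ell_k$ of it. So two leaves whose last common ancestor has level $k$ are at distance at least $5\ell_{k-1}$. Since $\sum_{k\geq1}2^{k-1}(5\ell_{k-1})^{-2}<1$, the leaves form a sparse set. By \eqref{eq: many_bad},
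\[
\PP(\text{some $*$-circuit of bad sites crosses }(n,z))\leq(41^4\delta)^{2^n}.
\]

Now take a $*$-circuit around $[-1,1]^2$, and let $x$ be a point of largest norm on it. Choose $n\geq0$ with $2\ell_n\leq|x|<2\ell_{n+1}$. Because the circuit surrounds the origin, it has a point at distance at least $|x|$ from $x$. It therefore crosses $(n,z)$, where $z$ is a closest point to $x$ in $\ell_n\ZZ^2$. For each $n$, there are at most $81^2$ possibilities for $z$. The probability in the lemma is thus at most
\[
81^2\sum_{n\geq0}(41^4\delta)^{2^n}.
\]
By \eqref{eq: tests}, if $\lambda$ is large then this is at most $1/2$ for all $s$.
\end{proof}

We turn to Theorem~\ref{thm: influence}. We will replace the plus spins on $A$ by a weak field, and expand the magnetization to third order. The next lemma says that this expansion is a lower bound. The use of the Lee-Yang theorem to obtain inequalities of this kind goes back to Newman \cite{N}.

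\begin{lemma}\label{lem: cubic}
Let $\nu$ be a probability measure on a finite set $A\subset\ZZ^d$, and put
\[
V(x)=\sum_{y_1,y_2,y_3}\nu(y_1)\nu(y_2)\nu(y_3)|U_4(x,y_1,y_2,y_3)|.
\]
If $\alpha,\bar V>0$ satisfy $(G*\nu)(x)\geq\alpha$ and $V(x)\leq\bar V$, then
\[
M_{\beta_c}(A,x)\geq\tfrac56\big(\alpha^3/\bar V\big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Take a finite $\Lambda\supset A\cup\{x\}$, write $\langle\cdot\rangle=\langle\cdot\rangle_{\Lambda,\beta_c,0}$ and $Y=(\nu,\sigma)$, and define
\[
F(t)=\frac{\langle\sigma_xe^{tY}\rangle}{\langle e^{tY}\rangle}.
\]
For real $t\geq0$ this is the magnetization in the field $t\nu$, so $0\leq F(t)\leq M_{\beta_c}(A,x)$ by Griffiths' inequality.

Suppose that $t$ and $\zeta$ have positive real parts. Then neither $\langle e^{tY}\rangle$ nor
\[
\langle e^{tY+\zeta\sigma_x}\rangle=\langle e^{tY}\rangle\big(\cosh\zeta+F(t)\sinh\zeta\big)
\]
vanishes. This follows from the Lee-Yang theorem after adding a small positive field at every vertex, which is then removed by Hurwitz's theorem. As $\zeta$ varies, $-\coth\zeta$ takes every value with negative real part except $-1$. Since $F$ is analytic and not identically $-1$, it follows that $\operatorname{Re}F\geq0$ on the right half-plane. Because $F$ is also real on the positive axis, its Herglotz representation takes the form
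\[
F(t)=\theta t+\int_{[0,\infty)}\frac{t}{t^2+\omega^2}\,\pi(d\omega),
\]
with $\theta\geq0$ and $\pi$ a nonnegative measure. In particular, $F(t)/t$ is a convex function of $t^2$ for $t>0$. Since $F$ is odd and analytic near $0$, comparison with the tangent line at $0$ gives
\[
F(t)\geq F'(0)t+\tfrac16F'''(0)t^3\quad\text{for all }t\geq0.
\]
Here $F'(0)=\langle\sigma_xY\rangle$, and $F'''(0)$ is the joint cumulant of $\sigma_x,Y,Y,Y$. Letting $\Lambda\uparrow\ZZ^d$, we obtain $M_{\beta_c}(A,x)\geq\alpha t-\bar Vt^3/6$. Now take $t=(\alpha/\bar V)^{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: influence}]
Let $A\subset B_{2s}$ be $s$-thick and let $x\in B_{3s}$. By the last-exit decomposition, there is a measure $e_A$ on $A$ (its equilibrium measure) such that $(\Gamma*e_A)(w)=P_w(\text{the walk visits }A)$ for all $w$. Summing over $w\in B_s$ and using \eqref{eq: green} gives $\frac12\#B_s\leq Cs^2e_A(A)$. Thus $e_A(A)\geq cs^{d-2}$. Since $\Gamma*e_A\leq1$, the probability measure $\nu=e_A/e_A(A)$ satisfies
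\begin{equation}\label{eq: potential}
\sum_y\nu(y)[w-y]^{2-d}\leq Cs^{2-d}\quad\text{for all }w\in\ZZ^d.
\end{equation}
We apply Lemma~\ref{lem: cubic} to this $\nu$. Put
\[
S(x)=\sum_wG(x-w)\big((G*\nu)(w)\big)^3.
\]

Suppose first that $d\geq5$. By (E) we may take $\alpha=cs^{2-d}$. The infrared bound, \eqref{eq: potential} and the inclusion $A\subset B_{2s}$ give $(G*\nu)(w)\leq C(s+|w|)^{2-d}$. So by \eqref{eq: tree},
\[
V(x)\leq2S(x)\leq C\sum_w[x-w]^{2-d}(s+|w|)^{6-3d}\leq Cs^{8-3d}.
\]
Lemma~\ref{lem: cubic} yields $M_{\beta_c}(A,x)\geq c/s$, as required.

For the rest of the proof, $d=4$. Put $W(n)=n^2g(n)$, so that $c/\log n\leq W(n)\leq C$ for $n\geq2$. Since these bounds do not match, we have to select the scale. Let
\[
\rho(n,n')=\max\{n/n',n'/n\}^{1/4},
\]
and call an integer $R\geq1$ \emph{regular} if $W(n)\leq W(R)\rho(n,R)$ for all $n\geq1$.

There are arbitrarily large regular integers. Indeed, given $n_0\geq2$, let $R$ maximize $n\mapsto W(n)/\rho(n,n_0)$. Then for all $n$,
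\[
W(n)\leq W(R)\frac{\rho(n,n_0)}{\rho(R,n_0)}\leq W(R)\rho(n,R).
\]
Also $\rho(R,n_0)\leq W(R)/W(n_0)\leq C\log n_0$, so $R\to\infty$ as $n_0\to\infty$.

Let $R\geq20$ be regular, and take $s=\lfloor R/20\rfloor$. Every $y\in A$ has $\|x-y\|_1\leq20s\leq R$, so by (E) we may take
\begin{equation}\label{eq: alpha}
\alpha=g(R)=W(R)R^{-2}.
\end{equation}
By \eqref{eq: potential} and the Cauchy-Schwarz inequality, for all $w$,
\begin{equation}\label{eq: potential_4}
\nu(w)\leq\sum_y\nu(y)[w-y]^{-2}\leq CR^{-2}\quad\text{and}\quad\sum_y\nu(y)[w-y]^{-1}\leq CR^{-1}.
\end{equation}

We claim that
\begin{equation}\label{eq: S_bound}
S(x)\leq CW(R)^4R^{-4}.
\end{equation}
Regularity and (E) give $G(y)\leq CW(R)[y]^{-2}\rho([y],R)$ for all $y$. If $|w|>R$, then $G(x-w)$ and $(G*\nu)(w)$ are both at most $CW(R)R^{-1/4}|w|^{-7/4}$. These $w$ contribute at most
\[
CW(R)^4R^{-1}\sum_{|w|>R}|w|^{-7}\leq CW(R)^4R^{-4}
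\]
to $S(x)$. If $|w|\leq R$, we use the bound $G(y)\leq CW(R)R^{1/4}[y]^{-9/4}$, which holds for $|y|\leq2R$. Since $\frac94=\frac23\cdot2+\frac13\cdot\frac{11}4$, H\"older's inequality and \eqref{eq: potential_4} give
\[
\Big(\sum_y\nu(y)[w-y]^{-9/4}\Big)^3\leq CR^{-4}\sum_y\nu(y)[w-y]^{-11/4}.
\]
By \eqref{eq: convolution}, the contribution of these $w$ is therefore at most
\[
CW(R)^4R^{-3}\sum_y\nu(y)\sum_w[x-w]^{-9/4}[w-y]^{-11/4}\leq CW(R)^4R^{-3}\sum_y\nu(y)[x-y]^{-1}.
\]
Another use of \eqref{eq: potential_4} proves \eqref{eq: S_bound}.

Now fix $L\geq1$, and split the sum defining $V(x)$ into two parts. By (F), the terms in which $x,y_1,y_2,y_3$ are at distance more than $L$ from one another contribute at most $Cb(L)^{-c}S(x)$. For the other terms we use \eqref{eq: tree} and the infrared bound. Up to relabeling, $y_1$ is within distance $L$ of a point $y$, which is either $x$ or $y_2$. By \eqref{eq: potential_4}, with $C_L$ depending only on $L$,
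\[
\sum_{y_1:|y_1-y|\leq L}\nu(y_1)[w-y_1]^{-2}\leq C_LR^{-2}[w-y]^{-1}\quad\text{and}\quad\sum_{y_3}\nu(y_3)[w-y_3]^{-2}\leq CR^{-2}.
\]
So these terms contribute at most
\[
C_LR^{-4}\sum_{y_2}\nu(y_2)\sum_w\Big([x-w]^{-3}[w-y_2]^{-2}+[x-w]^{-2}[w-y_2]^{-3}\Big)\leq C_LR^{-5},
\]
again by \eqref{eq: convolution} and \eqref{eq: potential_4}. Altogether,
\[
V(x)\leq Cb(L)^{-c}W(R)^4R^{-4}+C_LR^{-5}.
\]

We put this bound and \eqref{eq: alpha} into Lemma~\ref{lem: cubic}. Both are uniform in $A$ and $x$, so
\begin{equation}\label{eq: final}
\big(sM_{\beta_c}(s)\big)^{-2}\leq Cb(L)^{-c}W(R)+\frac{C_L}{RW(R)^3}.
\end{equation}
Let $R\to\infty$ through regular integers. For fixed $L$, the last term tends to zero by \eqref{eq: DP}. If $\sum_yG(y)^2=\infty$, then the first term on the right can be made as small as we wish, uniformly in $R$, by taking $L$ large. If $\sum_yG(y)^2<\infty$, then that term tends to zero, because (E) gives
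\[
W(R)^2\leq C\sum_{R/2\leq\|y\|_1\leq R}G(y)^2\to0.
\]
In either case $sM_{\beta_c}(s)\to\infty$ along these scales.
\end{proof}

\section{Proofs of Corollaries~\ref{cor: minority}, \ref{cor: threshold} and \ref{cor: FK}}\label{sec: corollaries}

\begin{proof}[Proof of Corollary~\ref{cor: minority}]
Let $\epsilon=\epsilon(d,1)$ be given by Theorem~\ref{thm: main}. If $|\beta-\beta_c|\leq\epsilon$ and $|h|\leq\epsilon$, then under every Gibbs measure with parameters $(\beta,h)$ there is a.s.\ an infinite plus cluster. Flipping all spins replaces $h$ by $-h$, so there is also an infinite minus cluster. Since $\mu^-_{\beta_c+\epsilon}$ is a Gibbs measure with $h=0$, we have $\beta_+\geq\beta_c+\epsilon$.
\end{proof}

For the other two corollaries we use the Edwards-Sokal coupling \cite[Chapters~4 and 5]{G}. It couples $\sigma$, with law $\mu^-_\beta$, to a wired FK-Ising configuration with parameter $p=1-e^{-2\beta}$. Given $\sigma$, the FK configuration keeps each edge with equal end spins independently with probability $p$, and it keeps no other edge. Every vertex in an infinite FK cluster has spin $-1$, and the origin lies in such a cluster with probability $-\mu^-_\beta[\sigma_0]$.

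\begin{proof}[Proof of Corollary~\ref{cor: threshold}]
For $\beta=\beta_c$ and $r=1-e^{-2\beta_c}$, our open edges can be coupled to be a subset of the FK configuration. By (C), that configuration has no infinite cluster. So for almost every $\sigma$, the critical probability of the plus spins is at least $1-e^{-2\beta_c}$. For the opposite inequality, apply Theorem~\ref{thm: main} with $(\beta,h)=(\beta_c,0)$ to each rational $r\in(1-e^{-2\beta_c},1]$, and use Fubini's theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: FK}]
Let $p=1-e^{-2\beta}$ with $\beta_c<\beta\leq\beta_c+\epsilon(d,1)$. By Theorem~\ref{thm: main}, the coupled spin configuration a.s.\ has an infinite plus cluster. This is an infinite connected subset of $\ZZ^d$, and none of its vertices belongs to the infinite FK cluster.
\end{proof}

\begin{thebibliography}{99}

\bibitem{A} M. Aizenman, \emph{Geometric analysis of $\varphi^4$ fields and Ising models. Parts I and II}, Comm. Math. Phys. \textbf{86} (1982), 1--48.

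\bibitem{ABL} M. Aizenman, J. Bricmont, and J. L. Lebowitz, \emph{Percolation of the minority spins in high-dimensional Ising models}, J. Stat. Phys. \textbf{49} (1987), 859--865.

\bibitem{ADC} M. Aizenman and H. Duminil-Copin, \emph{Marginal triviality of the scaling limits of critical 4D Ising and $\phi_4^4$ models}, Ann. of Math. \textbf{194} (2021), 163--235.

\bibitem{ADS} M. Aizenman, H. Duminil-Copin, and V. Sidoravicius, \emph{Random currents and continuity of Ising model's spontaneous magnetization}, Comm. Math. Phys. \textbf{334} (2015), 719--742.

\bibitem{AF} M. Aizenman and R. Fern\'andez, \emph{On the critical behavior of the magnetization in high-dimensional Ising models}, J. Stat. Phys. \textbf{44} (1986), 393--454.

\bibitem{BDNS} B. Bock, M. Damron, C. M. Newman, and V. Sidoravicius, \emph{Percolation of finite clusters and shielded paths}, J. Stat. Phys. \textbf{179} (2020), 789--807.

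\bibitem{BLM} J. Bricmont, J. L. Lebowitz, and C. Maes, \emph{Percolation in strongly correlated systems: the massless Gaussian field}, J. Stat. Phys. \textbf{48} (1987), 1249--1268.

\bibitem{CK} A. Coniglio and W. Klein, \emph{Clusters and Ising critical droplets: a renormalisation group approach}, J. Phys. A \textbf{13} (1980), 2775--2780.

\bibitem{CNPR} A. Coniglio, C. R. Nappi, F. Peruggi, and L. Russo, \emph{Percolation and phase transitions in the Ising model}, Comm. Math. Phys. \textbf{51} (1976), 315--323.

\bibitem{DPR} A. Drewitz, A. Pr\'evost, and P.-F. Rodriguez, \emph{The sign clusters of the massless Gaussian free field percolate on $\ZZ^d$, $d\geq3$ (and more)}, Comm. Math. Phys. \textbf{362} (2018), 513--546.

\bibitem{DP} H. Duminil-Copin and R. Panis, \emph{New lower bounds for the (near) critical Ising and $\varphi^4$ models' two-point functions}, Comm. Math. Phys. \textbf{406} (2025).

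\bibitem{EGPS} D. van Engelenburg, C. Garban, R. Panis, and F. Severo, \emph{One-arm exponents of the high-dimensional Ising model}, preprint (2025).

\bibitem{FV} S. Friedli and Y. Velenik, \emph{Statistical Mechanics of Lattice Systems}, Cambridge University Press, 2017.

\bibitem{FSS} J. Fr\"ohlich, B. Simon, and T. Spencer, \emph{Infrared bounds, phase transitions and continuous symmetry breaking}, Comm. Math. Phys. \textbf{50} (1976), 79--95.

\bibitem{GHS} R. B. Griffiths, C. A. Hurst, and S. Sherman, \emph{Concavity of magnetization of an Ising ferromagnet in a positive external field}, J. Math. Phys. \textbf{11} (1970), 790--795.

\bibitem{G} G. R. Grimmett, \emph{The Random-Cluster Model}, Springer, 2006.

\bibitem{GHK} G. R. Grimmett, A. E. Holroyd, and G. Kozma, \emph{Percolation of finite clusters and infinite surfaces}, Math. Proc. Cambridge Philos. Soc. \textbf{156} (2014), 263--279.

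\bibitem{JL} J. Jiang and S. Lang, \emph{Coexistence of infinite clusters for percolation and Ising model on $\ZZ^d$}, arXiv:2609.29806 (2026).

\bibitem{LL} G. F. Lawler and V. Limic, \emph{Random Walk: A Modern Introduction}, Cambridge University Press, 2010.

\bibitem{MMS} A. Messager and S. Miracle-Sol\'e, \emph{Correlation functions and boundary conditions in the Ising ferromagnet}, J. Stat. Phys. \textbf{17} (1977), 245--262.

\bibitem{MP} M. Mihailescu and R. Peled, \emph{Entropic repulsion to the middle layer}, arXiv:2609.07578 (2026).

\bibitem{MK} H. M\"uller-Krumbhaar, \emph{Percolation in a lattice system with particle interaction}, Phys. Lett. A \textbf{50} (1974), 27--28.

\bibitem{N} C. M. Newman, \emph{Inequalities for Ising models and field theories which obey the Lee-Yang theorem}, Comm. Math. Phys. \textbf{41} (1975), 1--9.

\bibitem{R} B. R\'ath, \emph{A short proof of the phase transition for the vacant set of random interlacements}, Electron. Commun. Probab. \textbf{20} (2015), no.~3.

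\end{thebibliography}

\end{document}
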